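\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\LL}{\mathscr L}
\newcommand{\PP}{\mathscr P}
\newcommand{\Sg}{\mathscr S}
\newcommand{\G}{\mathcal G}
\newcommand{\bh}{\mathbf h}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\OL}{\mathrm O_\Lambda}
\newcommand{\dd}{\,\mathrm d}

\title{KPZ fixed point from ASEP plus general speed-change drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

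\begin{document}

\begin{abstract}
We consider symmetric simple exclusion, on $\Z$ or on a ring, with an arbitrary local change of speed of size $\e$. Such a process has in general no known invariant measure, no duality and no attractiveness. If its flux has non-zero curvature, we prove that the height function converges to the KPZ fixed point at all times $\e^{-4}\ll t\le\e^{-4-\kappa}$. This is polynomially beyond the time scale of the KPZ equation. The initial data are deterministic, and the Tracy--Widom GOE and GUE laws are special cases. One ingredient is a comparison principle for non-attractive dynamics that holds up to stretched-exponential times.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The Kardar--Parisi--Zhang (KPZ) equation \cite{KPZ} for a growing interface is
\begin{equation}\label{eq:kpz}
\partial_T\mathcal H=\tfrac12\partial_X^2\mathcal H+\tfrac12(\partial_X\mathcal H)^2+\xi,
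\end{equation}
where $\xi$ is a space-time white noise. Its Cole--Hopf solution is $\mathcal H=\log\bZ$, where $\bZ$ solves the stochastic heat equation (SHE)
\begin{equation}\label{eq:she}
\partial_T\bZ=\tfrac12\partial_X^2\bZ+\bZ\xi.
\end{equation}
There are two universality conjectures for one-dimensional particle systems. The weak one says that a weakly driven system converges to \eqref{eq:kpz}. The strong one says that on longer scales the fluctuations have size $T^{1/3}$ and converge to the \emph{KPZ fixed point} of \cite{MQR}. Neither conjecture asks that the invariant measures be known, and for a typical system they are not.

Yang \cite{Y24} took up the weak conjecture for the following such systems on a ring of $N$ sites.
\begin{enumerate}
\item Each site carries a spin $\eta_x=\pm1$, and $\mathfrak d$ is an arbitrary local function of the spins.
\item Unequal spins at $x,x+1$ are swapped at rate $\frac12N^2\pm\frac12(N^{3/2}+N^\alpha\mathfrak d[\tau_x\eta])$, where $\pm$ is the sign of $\eta_{x+1}$.
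\end{enumerate}
He predicted a KPZ equation limit for all $\alpha\le3/2$, proved it for $\alpha=1$, and identified a barrier for his method at $\alpha=5/4$. For $\alpha>3/2$ the general drift is the dominant source of nonlinearity, and the strong conjecture becomes the relevant one.

\emph{We prove convergence to the KPZ fixed point for every $\alpha\in(3/2,2)$, and on the infinite lattice, throughout a polynomial window of times.} The only condition on $\mathfrak d$ is that its flux has non-zero curvature. The precise statement is Theorem \ref{thm:main}. To our knowledge, this is the first KPZ fixed point limit for an exclusion process with general speed change. The proof also gives the KPZ equation limit for $\alpha\le3/2$.

\subsection{Background}
The KPZ equation was derived from the asymmetric simple exclusion process (ASEP) in \cite{BG}. Later derivations for particle systems, such as \cite{DT,GJ,GJS,GP,Y23}, use product invariant measures. The work \cite{GRS} uses an explicit non-product one. Continuum growth models are treated in \cite{HQ}. The closest result to ours is \cite{Y24}.

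Convergence to the KPZ fixed point is known for TASEP \cite{MQR}, for ASEP \cite{ACH}, and for the KPZ equation itself \cite{QS,V,Wu}. Recent preprints report the corresponding limit for some non-solvable first- and last-passage percolation models; see the account in \cite{KSZ}. All these models are monotone in the initial height. A general speed change destroys this property along with the invariant measures.

\subsection{The methods in this paper}
The proof has three parts.
\begin{enumerate}
\item We show that the dynamics preserves the order of height functions, in law, up to a stretched-exponentially small error.
\item We construct two \emph{companion} dynamics, one growing slightly faster than ours and one slightly slower. Both leave the same weakly interacting Gibbs measure invariant, up to a negligible error. By (1), they enclose our process.
\item We compare each companion with \eqref{eq:kpz} by a Lindeberg interpolation. It is applied to the logarithm of the Cole--Hopf transform, so errors grow only polynomially in time.
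\end{enumerate}
Several ingredients are borrowed. Correcting a product reference measure goes back to \cite{FUY}, and flows are used to control entropy production in \cite{JM}. Our decay estimate follows the compactness method of Avellaneda and Lin \cite{AL}. The Boltzmann--Gibbs argument is in the tradition of \cite{KL,GJ,Y23}. The approximation of general data by conditioned equilibrium data appears in \cite{Y18}.

\subsection{What remains open}
We do not prove the strong conjecture at fixed $\e$, which corresponds to $\alpha=2$. The exponent $\kappa$ is small and we have not optimized it. The convergence is that of finite-dimensional distributions at one time. Initial data with a macroscopic slope, such as the fully packed step, are not covered.

\section{The model and main results}

Let $N$ be even or infinite, and set $\T_N=\Z/N\Z$ and $\T_\infty=\Z$. A \emph{height function} is a map $h:\T_N\to\Z$ with $h_x\equiv x\pmod 2$ and $\eta_x:=h_x-h_{x-1}\in\{\pm1\}$. Swapping $\eta_x$ and $\eta_{x+1}$ adds $\eta_{x+1}-\eta_x$ to $h_x$ and changes no other height. We write $\nabla_xF$ for the resulting increment of a function $F$. The process $h(t)$ has generator and semigroup
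\begin{equation}\label{eq:gen}
\LL=\tfrac12\sum_x\big(1+\e\,\mathfrak a[\tau_x\eta]\big)\nabla_x,\qquad \PP_t=e^{t\LL}.
\end{equation}
Here $(\tau_x\eta)_y=\eta_{x+y}$, and $\mathfrak a$ is any function of $\eta_{-R+1},\dots,\eta_R$ with $|\mathfrak a|\le R$. The integer $R$ is fixed, while $\mathfrak a$ may depend on $\e$.

Let $\E^\sigma$ be the product expectation with mean spin $\sigma$. The microscopic current and the flux are
\[
\mathfrak j:=\tfrac12\mathfrak a\cdot(\eta_1-\eta_0),\qquad J(\sigma):=\E^\sigma\mathfrak j .
\]
We assume that $J''(0)=1$. Whenever $|J''(0)|$ is bounded below, this can be arranged by rescaling $\e$ and, if needed, replacing $h$ by $-h$.

Put $M:=\e^2N$, and let $|X-Y|$ denote distance in $\R/M\Z$. For constants $v,r$ specified below, define
\[
\bh_{T,X}:=\e\,h_{\e^{-2}X-vt}(t)-rt,\qquad t=\e^{-4}T,
\]
with linear interpolation in space. We consider deterministic initial data with
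\begin{equation}\label{eq:reg}
|\bh_{0,X}-\bh_{0,Y}|\le\theta+\e^{-\kappa}|X-Y|^{1/2}\qquad\text{for all }X,Y.
\end{equation}
On the scale of the fixed point, the initial and final profiles are
\[
\mathfrak h^\e_0(x):=2^{1/3}T^{-1/3}\,\bh_{0,\,2^{1/3}T^{2/3}x},\qquad
\mathfrak h^\e(x):=2^{1/3}T^{-1/3}\big(\bh_{T,\,2^{1/3}T^{2/3}x}+\tfrac T{24}\big).
\]
Let $\mathcal S(y,x)$ be the Airy sheet of \cite{DOV}.

\begin{theorem}\label{thm:main}
There are $\kappa=\kappa(R)>0$ and constants $v=\e J'(0)+o(\e)$ and $r=\e^2J(0)+o(\e^2)$, depending only on $\e$ and $\mathfrak a$, with the following property. Let $\e\to0$ and $T\to\infty$, with $T\le\e^{-\kappa}$ and $T^2\le M\le\infty$. Assume \eqref{eq:reg} with $\theta=o(T^{1/3})$.
\begin{enumerate}
\item Suppose $\mathfrak h_0^\e(x)\le C(1+|x|)$, and that $\mathfrak h_0^\e$ converges locally uniformly to a continuous function $\mathfrak h_0$. Then the finite-dimensional distributions of $\mathfrak h^\e$ converge to those of the KPZ fixed point at time one,
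\[
x\mapsto\sup_{y\in\R}\big\{\mathfrak h_0(y)+\mathcal S(y,x)\big\}.
\]
\item Suppose $\bh_{0,X}=-a|X|^{1/2}+o(T^{1/3})$ uniformly in $X$, where $1\ll a\le T$. Then the limit is the parabolic Airy$_2$ process $\mathcal S(0,\cdot)$.
\end{enumerate}
\end{theorem}

In particular, from the alternating configuration, $2^{2/3}\mathfrak h^\e(0)$ converges to the Tracy--Widom GOE law. In case (2), $\mathfrak h^\e(0)$ converges to the GUE law.

\begin{theorem}\label{thm:kpz}
Let $T>0$ be fixed, and let $\e\to0$ with $M\to M_\infty\in(0,\infty]$. Assume \eqref{eq:reg} with $\theta\to0$. Suppose $\bh_{0,X}\le C(1+|X|)$, and that $\bh_{0,\cdot}$ converges locally uniformly to a continuous function. Then the finite-dimensional distributions of $\bh_{T,\cdot}$ converge to those of the solution of \eqref{eq:kpz} on $\R/M_\infty\Z$ with this initial condition.
\end{theorem}

To recover the model of \cite{Y24}, slow down time by $N^2$. Set $\mathfrak d_2:=\frac12\partial_\sigma^2\E^\sigma[\mathfrak d\cdot(1-\eta_0\eta_1)]|_{\sigma=0}$. Our normalization gives $\e=|N^{\alpha-2}\mathfrak d_2-N^{-1/2}|$. Theorem \ref{thm:kpz} then applies for $\alpha<3/2$, and for $\alpha=3/2$ if $\mathfrak d_2\ne1$. For $3/2<\alpha<2$ and $\mathfrak d_2\neq0$, we have $M\asymp N^{2\alpha-3}$, and Theorem \ref{thm:main} applies.

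Our last result is the comparison principle. It needs no condition on $J$. A function of $h$ is \emph{increasing} if it is non-decreasing for the pointwise order.

\begin{theorem}\label{thm:comp}
There are $c,C>0$, depending only on $R$, such that the following holds for $\e\le c$, for $\e^{-1}\le N<\infty$, and for $t\ge1$. If $F$ is increasing with values in $[0,1]$, then $\PP_tF$ is within $CtN^2\exp(-\e^{-c})$ of an increasing function in the supremum norm.
\end{theorem}

\subsection{Outline of the paper}
Section \ref{sec:proof} deduces Theorems \ref{thm:main} and \ref{thm:kpz} from four inputs. Sections \ref{sec:bg} and \ref{sec:lind} compare the companions with the KPZ equation. Section \ref{sec:tools} constructs the companions. Section \ref{sec:comp} proves Theorem \ref{thm:comp}, and the appendix treats the Gibbs measure.

\section{Notation}

\begin{itemize}
\item We set $\Theta:=\e^{-\kappa}$, $\Lambda:=\Theta^5$, $\ell:=\lfloor\e^{-9/10}\rfloor$ and $t_*:=\e^{-4}T$. The parameter $\e$ is always small.
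\item We write $a\lesssim b$ for $|a|\le Cb$. We write $a\preceq b$ if $|a|\le C_\delta\e^{-\delta}b$ for every $\delta>0$. We write $a=\OL(b)$ if $|a|\le C\Lambda^{C_0}b$, where $C_0$ is an absolute constant.
\item A \emph{polynomial} is a finite sum $f=\sum_A\hat f(A)\eta_A$, where $\eta_A=\prod_{x\in A}\eta_x$. All degrees below are bounded in terms of $R$. The \emph{range} of $f$ is the largest $|x|$ that occurs in it. We set
\[
\|f\|_\gamma:=\sum_A|\hat f(A)|\big(1+\max_{x\in A}|x|\big)^\gamma,\qquad \mathrm m_n(f):=\sum_{|A|=n}\hat f(A).
\]
For $\gamma\ge0$ these norms are submultiplicative and dominate the supremum norm. The \emph{masses} $\mathrm m_n$ satisfy $\E^\sigma f=\sum_n\mathrm m_n(f)\sigma^n$.
\item A \emph{shape} $g$ is a finite subset of $\Z$ modulo translation, and $|g|:=1+\operatorname{diam}g$. We identify the \emph{extensive polynomial} $G=\Gamma f:=\sum_xf[\tau_x\eta]$ with its kernel $G(g)=\sum_{A\in g}\hat f(A)$. We set $\|G\|_\gamma:=\sum_g|G(g)||g|^\gamma$. Its masses are those of $f$, and its range is the largest $|g|$ in its support.
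\item The generator of symmetric exclusion is $\Sg:=\frac12\sum_x\nabla_x$.
\end{itemize}

\section{Outline of the main arguments}

On the scale of \eqref{eq:kpz}, time is of order $\e^{-4}$ and heights are of order $\e^{-1}$. A change of $o(\e^3)$ in the rates should therefore be invisible. We use this freedom to make a Gibbs measure $\mu\propto e^H$ invariant. The Hamiltonian $H$ is found order by order in $\e$, by solving Poisson equations for $\Sg$ up to distance $\ell$. The required change of rates is typically of size $\e^{13/4}$. Adding a slightly larger bias gives it a definite sign.

A relative entropy estimate cannot remove this change on a large ring, because its cost is proportional to the volume. Theorem \ref{thm:comp} removes it at a cost that is negligible on every ring of polynomial size. The same theorem lets us enclose deterministic data between laws that have controlled density with respect to $\mu$.

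It then remains to study an almost stationary process. We pair its Cole--Hopf transform with an independent backward solution of \eqref{eq:she}. The drift of the logarithm of this pairing is an average of local functions against a probability vector. A Boltzmann--Gibbs principle shows that it is polynomially small per unit of KPZ time.

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:kpz}}\label{sec:proof}

Except in Step 1 below and in Section \ref{sec:comp}, we assume $\e^{-2}\lesssim N\le2\e^{-5}$ and $T\le\Theta$.

\subsection{The inputs}
We begin with the companions.

\begin{prop}\label{prop:companion}
There are an extensive polynomial $H$ and polynomials $w^\pm$, of range $O(\ell)$ and depending only on $\e$ and $\mathfrak a$, such that
\[
\|H\|_1\preceq\e,\qquad\|w^\pm\|_0\le\e^2,\qquad w^\pm=\pm\tfrac12\e^4\ell\,(\eta_1-\eta_0)+\tilde w^\pm,\qquad(\E^0|\tilde w^\pm|^2)^{1/2}\preceq\e^{13/4}.
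\]
Moreover, let $\LL^\pm:=\LL+\frac12\sum_xw^\pm[\tau_x\eta]\nabla_x$, and take adjoints with respect to counting measure. Then $\mathscr R^\pm:=e^{-H}(\LL^\pm)^*e^H$ satisfies $|\mathscr R^\pm|\le\e^8$.
\end{prop}

Let $\mu\propto\exp(H+\lambda\sum_x\eta_x)$ on $\{\pm1\}^{\T_N}$, with $\lambda$ chosen so that $\mu(\eta_0)=0$. Define the good set
\[
\G:=\Big\{\big|\textstyle\sum_{x\in I}\eta_x\big|\le\Lambda^2|I|^{1/2}\text{ for all arcs }I,\quad|\tilde w^\pm[\tau_x\eta]|\le\e^{16/5}\text{ for all }x\Big\}.
\]
Let $\G'$ be defined by the first condition alone, with $2\Lambda^2$ in place of $\Lambda^2$.

\begin{lemma}\label{lem:gibbs}
If $\kappa$ is small, then $\mu(\G^c)\le e^{-c\Lambda^4}$. Moreover, suppose $f:\R/M\Z\to\R$ satisfies $f(0)=0$ and $|f(X)-f(Y)|\le2\Theta|X-Y|^{1/2}$. With $\mu$-probability at least $e^{-\Lambda^2}$, the spins sum to zero and the height function vanishing at the origin satisfies
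\[
|\e h_x-f(\e^2x)|\le\Theta^{-1}(1+|\e^2x|)^{1/2}\qquad\text{for all }x.
\]
\end{lemma}

Call an initial law \emph{close to equilibrium} if the height at the origin is deterministic and the law of $\eta$ is at most $e^{\Lambda^2}\mu$. Under $\LL^\pm$, the density of $\eta(t)$ with respect to $\mu$ evolves by a Markov generator plus the potential $\mathscr R^\pm$. By the maximum principle it stays below $2e^{\Lambda^2}$ until time $t_*$. Hence
\begin{equation}\label{eq:good}
\mathbb P\big(\eta(t)\notin\G\big)\le e^{-\Lambda^3},\qquad t\le t_*.
\end{equation}

Fix points $X_1,\dots,X_k$. Let $B$ be a Brownian bridge on $\R/M\Z$, independent of everything else. Define random probability densities
\[
\psi^i(Y)\propto\exp\big(B(Y)-\Lambda^3(\Lambda^{-6}+|Y-X_i|)^{1/2}\big).
\]
Call $f$ \emph{$A$-regular} if $|f(X)-f(Y)|\le A(\e^2+|X-Y|)^{1/2}$ for all $X,Y$. Gaussian chaining gives
\begin{equation}\label{eq:bb}
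\mathbb P(B\text{ is not $A$-regular})\le e^{-cA^2},\qquad A\ge\Lambda.
\end{equation}
When $B$ is $\Lambda$-regular, we have
\begin{equation}\label{eq:psi}
\psi^i(Y)\lesssim\Lambda^6\exp\big(-\tfrac12\Lambda^3|Y-X_i|^{1/2}\big).
\end{equation}
Write $\bZ_{T,Y}[f]$ for the solution of \eqref{eq:she} on $\R/M\Z$ started from $e^f$, and set
\[
\mathbf I^i[f]:=\log\int\psi^i(Y)\bZ_{T,Y}[f]\dd Y.
\]
This quantity is monotone in $f$.

\begin{prop}\label{prop:lind}
If $\kappa$ is small, there are $v,r$ as in Theorem \ref{thm:main} such that the following holds. Run $\LL^+$ or $\LL^-$ from a law close to equilibrium, independently of $\xi$ and $B$. Then, for every $F:\R^k\to\R$,
\[
\big|\E F\big((\bh_{T,X_i})_i\big)-\E F\big((\mathbf I^i[\bh_{0,\cdot}])_i\big)\big|\lesssim\Lambda^{-1}\|F\|_{C^3}.
\]
\end{prop}

Finally, we quote the long-time limit of \eqref{eq:kpz} on $\R$, in the scaling that defines $\mathfrak h^\e$.

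\begin{theorem}[\cite{Wu}; see also \cite{QS,V}]\label{thm:wu}
As $T\to\infty$, the rescaled logarithm of the Green's function of \eqref{eq:she} converges in law to $\mathcal S$, locally uniformly in both variables. If the rescaled initial height is a fixed continuous function $\mathfrak f\le C(1+|\cdot|)$, then the rescaled solution converges in law, locally uniformly, to $\sup_y\{\mathfrak f(y)+\mathcal S(y,\cdot)\}$.
\end{theorem}

\subsection{Proof of Theorem \ref{thm:main}}

\emph{Step 1: reduction to a ring.} Suppose $N>2\e^{-5}$. Choose a multiple $N'$ of $4$ in $[\e^{-5},2\e^{-5}]$. Keep the initial height on $[-N'/4,N'/4]$ and extend it to $\T_{N'}$ by reflection. This preserves \eqref{eq:reg}, the linear upper bound and the local limit.

Couple the two processes with common clocks. With probability tending to one, their discrepancies travel a distance $O(t_*)\ll N'$ by time $t_*$. Since $|v|t_*\ll N'$, we may replace $N$ by $N'$.

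\emph{Step 2: enclosure.} Set $f(X):=\inf_Y\{\bh_{0,Y}+\Theta|X-Y|^{1/2}\}$. By \eqref{eq:reg}, this function is within $\theta$ of $\bh_{0,\cdot}$. Put
\[
f^\pm:=f\pm\big(\theta+3\Theta^{-1}(1+|X|)^{1/2}\big).
\]
Apply Lemma \ref{lem:gibbs} to $f\pm\Theta^{-1}(1+|X|)^{1/2}$, minus its value at $0$. Condition $\mu$ on the resulting event and shift the heights by a constant. This gives random initial data $\bh_0^\pm$, close to equilibrium, with
\[
f^-\le\bh_0^-\le\bh_{0,\cdot}\le\bh_0^+\le f^+.
\]

Let $F$ be an increasing function of $(\bh_{T,X_i})_i$, with values in $[0,1]$ and bounded $C^3$ norm. We regard it as a function of $h(t_*)$. By Theorem \ref{thm:comp}, replacing the initial data by $\bh_0^+$ lowers $\E F$ by at most $o(1)$.

Next we replace $\LL$ by $\LL^+$. With $\PP^+_t=e^{t\LL^+}$, we have
\[
\PP^+_{t_*-1}\PP_1F-\PP_{t_*}F=\int_0^{t_*-1}\PP_s^+(\LL^+-\LL)\PP_{t_*-s}F\dd s.
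\]
On $\G$, the function $w^+$ has the sign of $\eta_1-\eta_0$ whenever $\eta_0\ne\eta_1$, because $\e^{16/5}<\e^4\ell$. Thus $(\LL^+-\LL)G\ge0$ on $\G$ for every increasing $G$. By Theorem \ref{thm:comp} and \eqref{eq:good}, the mean of the integral under the law of $\bh_0^+$ is at least $-o(1)$. Also, $\PP_1F$ and $\PP_1^+F$ both equal $F+O(\e)$.

Proposition \ref{prop:lind} now gives the upper bound below. The lower bound is symmetric:
\begin{equation}\label{eq:sandwich}
\E F\big((\mathbf I^i[f^-])_i\big)-o(1)\le\E F\big((\bh_{T,X_i})_i\big)\le\E F\big((\mathbf I^i[f^+])_i\big)+o(1).
\end{equation}

\emph{Step 3: the limit.} Take $X_i=2^{1/3}T^{2/3}x_i$. We may assume that $B$ is $\Lambda$-regular. The mean of $\bZ$ solves the heat equation, and $f^\pm$ is H\"older-$\frac12$ with constant $2\Theta$. Hence
\[
\E\bZ_{T,Y}[f^\pm]\le\exp\big(C\Theta^2+2\Theta|Y-X_i|^{1/2}\big).
\]
By \eqref{eq:psi}, the region $|Y-X_i|\ge\Lambda^{-1}$ contributes at most $e^{-\Lambda}$ to the mean of $\exp\mathbf I^i[f^\pm]$.

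In the remaining region, we replace $\bZ$ by the solution on $\R$ with the same periodic initial data. To do so, let the two noises agree on $(-M/2,M/2)$. Both solutions dominate the solution with Dirichlet conditions at $\pm M/2$. By the linear bound on $f^\pm$, each exceeds it in mean by at most
\[
\exp(CT^{1/3}-cM^2/T)\le e^{-c'T^3}.
\]
The lower bounds in the next two paragraphs show that the solution on $\R$ is at least $e^{-T}$ near $X_i$ with high probability. So both errors are negligible.

In case (1), the rescaled $f^\pm$ converge locally uniformly to $\mathfrak h_0$. Restrict the initial data to $|y|\le j$ and use the first part of Theorem \ref{thm:wu}. This gives the asymptotic lower bound $\sup_{|y|\le j}\{\mathfrak h_0(y)+\mathcal S(y,x_i)\}$. For the upper bound, the rescaled $f^\pm$ are eventually below the fixed function $\max(\mathfrak h_0+1/j,\,C'|y|-j)$, where $C'$ is large and independent of $j$. The second part of Theorem \ref{thm:wu} applies to this function. The two bounds meet as $j\to\infty$, since $\mathcal S$ is continuous with parabolic decay \cite{DOV}.

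In case (2), restrict the initial data to $|Y|\le a^{-2}$ for the lower bound. This costs $O(\log T)+o(T^{1/3})$. For the upper bound use $1/j+\max(-j|y|^{1/2},\,|y|-j)$. Both bounds tend to $\mathcal S(0,x_i)$.

All these bounds hold jointly in $i$. Smooth bounded increasing functions determine convergence in law, so \eqref{eq:sandwich} completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:kpz}}
Steps 1 and 2 and the first paragraph of Step 3 are unchanged. If $M\to\infty$, we pass to $\R$ as above. The functions $f^\pm$ converge locally uniformly to the limiting initial height, with a linear upper bound. The solution of \eqref{eq:she} is positive. It is continuous in mean with respect to $Y$, to such data, and to a finite period $M$. Thus $(\mathbf I^i[f^\pm])_i$ converges to $(\mathcal H_{T,X_i})_i$, and \eqref{eq:sandwich} applies. \qed

\section{Homogenization and the Boltzmann--Gibbs principle}\label{sec:bg}

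In this section and the next, the process has generator $\LL^+$ or $\LL^-$ and starts close to equilibrium. Its rates lie in $[\frac14,\frac34]$. For $y<z$, let $h^{yz}$ be obtained by exchanging $\eta_y$ and $\eta_z$ while keeping the heights outside $[y,z)$. We only use $|y-z|\lesssim\e^{-3/2}$.

\begin{definition}\label{def:adm}
Weights $\Xi_x(t,h)$ are \emph{admissible with charge} $q\in\{1,2\}$ if $|\Xi_x|\lesssim\e^{-2}$ and there are $P_x(t,h)\ge0$ with the following properties. First, $\sum_xP_x\lesssim1$ and $P_x(t,h^{yz})\asymp P_x(t,h)$. Second, on $\G'$,
\[
P_x=\OL(\e^2),\qquad\Xi_x=\OL(P_x),\qquad e^{-q\e(h^{yz}_x-h_x)}\Xi_x(t,h^{yz})-\Xi_x(t,h)=\OL\big(\e^3|y-z|P_x\big).
\]
For such weights and a polynomial $f$, we set
\[
\langle f\rangle:=\e^4\int_0^{t_*}\sum_x\E\big[\Xi_x(t,h(t))\,f[\tau_x\eta(t)]\big]\dd t.
\]
\end{definition}

The local function to be homogenized is $W$, defined by
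\begin{equation}\label{eq:W}
\e^2W:=\tfrac12(e^{\e\eta_1}-1)(e^{-\e\eta_0}-1)+\tfrac\e2\mathfrak a\cdot(e^{\e(\eta_1-\eta_0)}-1)-r-\tfrac12v\sinh(\e)(\eta_0+\eta_1).
\end{equation}

\begin{theorem}\label{thm:bg}
There are $v,r$ as in Theorem \ref{thm:main} such that $\langle W\rangle=\OL(\e^{17/8})$ for all admissible weights of charge $1$. For charge $2$ we have $\langle\eta_0\eta_1\rangle=\OL(\e)$.
\end{theorem}

\subsection{Entropy production}
Give each height function the mass $\hat\mu(h):=\mu(\eta)$. Let $g_t$ be the density of $h(t)$ with respect to $\hat\mu$. Set
\[
\mathfrak D_x(t):=\int(\nabla_x\sqrt{g_t})^2\dd\hat\mu,\qquad\mathfrak D:=\sum_x\mathfrak D_x.
\]
The inequality $a\log(b/a)\le2\sqrt a(\sqrt b-\sqrt a)$ gives
\[
\frac{\mathrm d}{\mathrm dt}\int g_t\log g_t\dd\hat\mu\le2\int\sqrt{g_t}\,\LL^\pm\sqrt{g_t}\dd\hat\mu\le\int\mathscr R^\pm g_t\dd\hat\mu-\tfrac14\mathfrak D(t).
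\]
The sums converge because the jump rates are bounded. The initial entropy is at most $\Lambda^2$.

For a lower bound on the final entropy, shift the heights so that the initial height at the origin is zero. The measure $e^{-\e^5|h_0|}\hat\mu$ has mass $O(\e^{-5})$, and $\E|h_0(t)|\le2t$. By Jensen's inequality, the final entropy is at least $-C\log(1/\e)$. Therefore
\begin{equation}\label{eq:dir}
\int_0^{t_*}\mathfrak D(t)\dd t\le\Lambda^3.
\end{equation}

\subsection{Exchanging two spins}
The quantity
\[
D_{yz}:=H(h^{yz})-H(h)+q\e(h_0^{yz}-h_0)
\]
is a polynomial in the spins within distance $O(\ell)$ of $\{y,z\}$. It satisfies $\|D_{yz}\|_0\preceq\e$.

\begin{lemma}\label{lem:exch}
If $|\phi|\le1$ and $\phi$ does not depend on $\eta_y,\eta_z$, then
\[
\big\langle\phi\,(\eta_y-\eta_z)(1+\tfrac12D_{yz})\big\rangle=\OL\Big(\e^3|y-z|\sup_{\G'}|\phi|+\e^3\Big).
\]
\end{lemma}

\begin{proof}
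Write $\sigma_xh:=h^{x+y,x+z}$. This map is a composition of at most $2|y-z|$ nearest-neighbor swaps, and it uses each bond at most twice. Every intermediate configuration comes from $\eta$ by shifting one interval by one site and altering at most three sites. Since $H$ is translation invariant, it changes by $O(\|H\|_1)$ along the way. Cauchy--Schwarz along the path gives
\begin{equation}\label{eq:move}
\sum_x\int\big(\sqrt{g_t\circ\sigma_x}-\sqrt{g_t}\big)^2\dd\hat\mu\lesssim|y-z|^2\,\mathfrak D(t).
\end{equation}

We may replace $\frac12D_{yz}$ by $\tanh(\frac12D_{yz})$ at cost $\OL(\e^3)$. By \eqref{eq:good}, we may also restrict the term of index $x$ to the set where $h$ or $\sigma_xh$ lies in $\G$. This set is $\sigma_x$-invariant and contained in $\G'$.

Put $m:=e^{q\e h_x}\hat\mu$. The translate of $D_{yz}$ by $x$ is $D=\log(m\circ\sigma_x/m)$. So the measure $(1+\tanh\frac D2)m$ is invariant under $\sigma_x$, while the translate of $\phi\,(\eta_y-\eta_z)$ changes sign. We may thus replace $a:=g_t\Xi_xe^{-q\e h_x}$ by $\frac12(a-a\circ\sigma_x)$. By admissibility,
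\[
|a-a\circ\sigma_x|\,m\le\OL(P_x)\big(|g_t-g_t\circ\sigma_x|+\e^3|y-z|\,g_t\circ\sigma_x\big)\hat\mu
\]
on our set. The second term gives the claimed bound, because $\sum_xP_x\lesssim1$. For the first, use $\sum_xP_x^2=\OL(\e^2)$, Cauchy--Schwarz, \eqref{eq:move} and \eqref{eq:dir}. Apart from the factor $\sup_{\G'}|\phi|$, it contributes
\[
\OL\Big(\e^4\cdot\e|y-z|\Big(t_*\int_0^{t_*}\mathfrak D\dd t\Big)^{1/2}\Big)=\OL(\e^3|y-z|).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:bg}}
We first describe a spreading step. Let $f$ be a polynomial of range $O(L)$, where $L\lesssim\e^{-3/2}$. Choose disjoint blocks $I_1,I_2,\dots$ of length $L$, beyond the support of $f$ and within distance $O(L)$ of the origin. Let $\pi_n$ be the product of the average spins in $I_1,\dots,I_n$.

In each monomial of $f$, move the $i$-th spin to a uniformly chosen site of $I_i$, one spin at a time. Lemma \ref{lem:exch} gives
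\begin{equation}\label{eq:spread}
\langle f\rangle=\sum_n\mathrm m_n(f)\langle\pi_n\rangle+\langle f'\rangle+\OL(\e^3L\|f\|_0),\qquad\|f'\|_0\preceq\e\|f\|_0.
\end{equation}
The polynomial $f'$ collects the terms containing some $D_{yz}$. It has range $O(L+\ell)$, and it depends on the weights only through $q$. By \eqref{eq:good},
\begin{equation}\label{eq:pi}
\langle\pi_n\rangle=\OL\big(L^{-\min(n,3)/2}\big).
\end{equation}
From now on $L=\lceil\e^{-3/2}\rceil$. The claim for charge $2$ follows at once from \eqref{eq:spread} and \eqref{eq:pi}.

Now let $q=1$. Write $r=\e^2(J(0)+a_0)$ and $v\sinh\e=\e^2(J'(0)+a_1)$. Taylor expansion of \eqref{eq:W} gives
\[
W=W_0+W_1-a_0-a_1\tfrac{\eta_0+\eta_1}2,\qquad W_0:=\mathfrak j-\tfrac12\eta_0\eta_1-J(0)-J'(0)\tfrac{\eta_0+\eta_1}2.
\]
Here $W_0$ and $W_1$ have bounded range, and $\|W_1\|_0\lesssim\e$. Since $J''(0)=1$, the masses of $W_0$ in degrees $0,1,2$ vanish.

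Apply \eqref{eq:spread} to $W_0$ with the shorter length $L_0=\lceil\e^{-7/8}\rceil$. The error is $\OL(\e^{17/8})$, and only products of $n\ge3$ block averages appear. In each product, use Lemma \ref{lem:exch} to replace the blocks one at a time by disjoint blocks of length $L$. The other $n-1\ge2$ factors have product $\OL(L_0^{-1})$ on $\G'$. So each replacement costs $\OL(\e^3L/L_0)=\OL(\e^{19/8})$. By \eqref{eq:pi}, the final products contribute $\OL(\e^{9/4})$. Collecting the terms that contain some $D_{yz}$, we get
\[
\langle W_0\rangle=\langle f_1\rangle+\OL(\e^{17/8}),
\]
where $f_1$ has range $O(L)$ and $\|f_1\|_0\preceq\e$.

Choose $a_1:=\mathrm m_1(f_1+W_1)$ and put $f_2:=f_1+W_1-a_1\frac{\eta_0+\eta_1}2$. Then $\|f_2\|_0\preceq\e$ and $\mathrm m_1(f_2)=0$. Two more spreading steps give
\begin{align*}
\langle f_2\rangle&=\mathrm m_0(f_2)\langle1\rangle+\langle f_2'\rangle+\OL(\e L^{-1}+\e^4L),\\
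\langle f_2'\rangle&=\mathrm m_0(f_2')\langle1\rangle+\OL(\e^2L^{-1/2}+\e^3).
\end{align*}
All these errors are $\OL(\e^{5/2})$. The choice $a_0:=\mathrm m_0(f_2+f_2')$ proves the bound on $\langle W\rangle$. The numbers $a_0,a_1\preceq\e$ depend only on $\e$ and $\mathfrak a$. \qed

\section{Proof of Proposition \ref{prop:lind}}\label{sec:lind}

We may assume $\|F\|_{C^3}\le1$. Let $\tilde\E$ be the expectation over $\xi$ and $B$.

\subsection{The backward solution}
Let $\Psi^i_s$, for $0\le s\le T$, solve the SHE backward in time from $\Psi^i_T=\psi^i$. We use the same noise for all $i$. Then $\mathbf I^i[f]=\log\int\Psi_0^ie^f$.

The Brownian bridge is invariant for the periodic KPZ equation, modulo additive constants \cite{FQ}. The function $\log\psi^i$ is a bridge plus a shift whose squared Cameron--Martin norm is $O(\Lambda^6\log\frac1\e)$. So, modulo constants, the law of $\log\Psi_s^i$ has a density with respect to the bridge whose $L^2$ norm is at most $e^{\Lambda^7}$. With \eqref{eq:bb}, this gives
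\begin{equation}\label{eq:Psireg}
\mathbb P(\log\Psi^i_s\text{ is not $A$-regular})\le e^{-cA^2},\qquad A\ge\Lambda^4.
\end{equation}

Put $\vartheta:=\Lambda^{-30}$, and let $K$ be the periodization of $(\pi\vartheta)^{-1}\operatorname{sech}(\cdot/\vartheta)$. Then $|K^{(j)}|\lesssim\vartheta^{-j}K$ for $j\le4$. If $f$ is $A$-regular and $A\sqrt\vartheta\le1$, then
\begin{equation}\label{eq:smooth}
K*e^f=e^{f+O(A\sqrt\vartheta)}.
\end{equation}
The same holds for Riemann sums of mesh $\e^2$.

\subsection{The interpolation}
Given $t$ and $h$, set $y_x:=\e^2(x+vt)$ and $Z_x:=e^{\e h_x-rt}$. Write $\Psi^i=\Psi^i_{\e^4t}$ and $\varphi^i:=K*\Psi^i$. Define
\[
\phi:=\e^2\sum_xK(\cdot-y_x)Z_x,\qquad\mathbf Y^i:=\int\Psi^i\phi=\e^2\sum_x\varphi^i(y_x)Z_x,
\]
and $U(t,h):=\tilde\E F((\log\mathbf Y^i)_i)$.

On $\G$, the rescaled height is $O(\Lambda^2)$-regular. By \eqref{eq:good}, \eqref{eq:psi} and \eqref{eq:smooth}, the quantities $\E U(t_*,h(t_*))$ and $\E U(0,h(0))$ are within $O(\Lambda^{-1})$ of the two expectations in the proposition. It remains to bound $\int_0^{t_*}\E(\partial_t+\LL^\pm)U\dd t$.

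Introduce the probability vectors and densities
\[
p_x^i:=\e^2\varphi^i(y_x)Z_x/\mathbf Y^i,\qquad\rho^i:=\Psi^i\phi/\mathbf Y^i,
\]
and put $P_x:=\sum_ip^i_x$. On $\G'$, the logarithm of $\varphi^i(y_x)Z_x$ varies by $O(1)$ over $\vartheta\e^{-2}$ sites. Hence $P_x=\OL(\e^2)$ there, for every realization of $\Psi^i$.

Let $F_i:=\partial_iF$ and $F_{ij}:=\partial_{ij}F-\delta_{ij}\partial_iF$, evaluated at $\log\mathbf Y$. Let $c_x$ be the rates of $\LL^\pm$. In reversed time, $\int\Psi^i\phi$ has drift $\frac12\int\Psi^i\phi''$ and cross-variations $\int\Psi^i\Psi^j\phi^2$. It\^o's formula and Taylor expansion in the jumps give
\begin{equation}\label{eq:ito}
(\partial_t+\LL^\pm)U=\tilde\E\Big[\sum_iF_i\mathsf D^i+\tfrac12\sum_{i,j}F_{ij}\mathsf Q^{ij}+O\Big(\e^3\sum_xP_x^3\Big)\Big],
\end{equation}
where
\begin{align*}
\mathsf D^i&=\sum_xp_x^i\Big\{\frac{\LL^\pm Z_x}{Z_x}-r+v\e^2\frac{(\varphi^i)'}{\varphi^i}(y_x)-\frac{\e^4}2\frac{(\varphi^i)''}{\varphi^i}(y_x)\Big\},\\
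\mathsf Q^{ij}&=\sum_xp_x^ip_x^j\,c_x\big(e^{\e(\eta_{x+1}-\eta_x)}-1\big)^2-\e^4\int\rho^i\rho^j.
\end{align*}
If $\log\Psi^i$ is $A$-regular, then $\sup\rho^i\lesssim\e^{-2}e^{2\e A}$ for every $h$. By \eqref{eq:good} and \eqref{eq:Psireg}, we may therefore ignore the event $h\notin\G$ in any term. We may likewise ignore the event that some $\log\Psi^i$ is not $\Lambda^4$-regular. The cubic term in \eqref{eq:ito} integrates to $\OL(\e^3)$.

\emph{The drift.} Replace the derivatives of $\varphi^i$ by centered differences, at cost $\OL(\e^7)$, and sum by parts. We use the identities
\begin{gather*}
\Sg Z_x-\tfrac12(Z_{x+1}+Z_{x-1}-2Z_x)=\tfrac12(e^{\e\eta_{x+1}}-1)(e^{-\e\eta_x}-1)Z_x,\\
Z_{x+1}-Z_{x-1}=\sinh(\e)(\eta_x+\eta_{x+1})Z_x.
\end{gather*}
On $\G$ we have $|w^\pm|\lesssim\e^{31/10}$. Thus
\[
\mathsf D^i=\e^2\sum_xp_x^iW[\tau_x\eta]+\OL(\e^{41/10}).
\]
On $\G'$, the exchange $h\mapsto h^{yz}$ changes each $\log\mathbf Y^j$ by $O(\e\sum_{y\le x<z}P_x)=\OL(\e^3|y-z|)$. So, for each realization of $(\xi,B)$, the weights $\Xi_x=F_ip^i_x$ are admissible with charge $1$. By Theorem \ref{thm:bg}, the drift contributes
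\[
\e^{-2}\tilde\E\langle W\rangle+\OL(\e^{1/10})=\OL(\e^{1/10}).
\]

\emph{The quadratic variation.} We have
\[
c_x\big(e^{\e(\eta_{x+1}-\eta_x)}-1\big)^2=\e^2(1-\eta_x\eta_{x+1})+O(\e^3).
\]
The error integrates to $\OL(\e)$. The weights $\Xi_x=\e^{-2}F_{ij}p_x^ip_x^j$ are admissible with charge $2$. By Theorem \ref{thm:bg}, the term $\eta_x\eta_{x+1}$ also contributes $\OL(\e)$.

When $h\in\G$ and all $\log\Psi^i$ are $\Lambda^4$-regular, \eqref{eq:smooth} gives
\[
\sum_xp_x^ip_x^j=\big(1+O(\Lambda^{-11})\big)\,\e^2\int\rho^i\rho^j,\qquad\sup\rho^i\lesssim\Lambda^8.
\]
The rest of $\mathsf Q^{ij}$ therefore integrates to $O(T\Lambda^{-3})$.

The total error is $O(\Lambda^{-1})+\OL(\e^{1/10})$. This is $O(\Lambda^{-1})$ if $\kappa$ is small. \qed

\section{Homogenization tools}\label{sec:tools}

This section proves Proposition \ref{prop:companion}.

\subsection{The shape process}
Fix a degree $n\ge2$. On kernels, $\Sg$ acts as the generator of $n$ symmetric exclusion particles seen modulo translation. This generator is symmetric. Let $\mathsf S_t$ be its semigroup, and let $o$ be the shape of $n$ consecutive sites. Label the particles by the stirring construction, so that each is a simple random walk. We need four facts.

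(a) Let $Q(g)$ be the average of $\frac12(d^2-d)$ over the distances $d$ between pairs of particles. Then $\Sg Q=1$. Indeed, for one pair, $\Sg d^2=2+\mathbf 1_{d=1}$ and $\Sg d=\mathbf 1_{d=1}$.

(b) For adjacent shapes, $\|\mathsf S_t(\delta_g-\delta_{g'})\|_0\lesssim t^{-1/2}$. To see this, use the same swaps in both systems, except on a bond that joins their two discrepancies. On that bond use independent clocks. The distance between the discrepancies is then a simple random walk absorbed at $0$.

(c) Write $\|\nabla K\|_0:=\sum_{g\sim g'}|K(g)-K(g')|$. Then
\[
\int_0^u\|\nabla\mathsf S_t\delta_g\|_0\dd t\lesssim\big(u\log(2+u)\big)^{1/2}.
\]
Indeed, by Cauchy--Schwarz, $\|\nabla\mathsf S_t\delta_g\|_0^2$ is at most a constant times the growth rate of the Shannon entropy of $\mathsf S_t\delta_g$. That entropy is $O(\log(2+t))$.

(d) Under diffusive scaling, the particles converge to independent Brownian motions. They are martingales, and their cross-variations at time $t$ have mean size $O(\sqrt t)$.

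\begin{lemma}\label{lem:decay}
Let $K$ be supported in $\{|g|\le s\}$, with $\sum_gK=0$. Set $\gamma=3$ if also $\sum_gKQ=0$, and $\gamma=2$ otherwise. For every $\delta>0$ and $t\ge s^2$,
\[
\|\mathsf S_tK\|_0\le C_\delta(s/\sqrt t)^{\gamma-\delta}\|K\|_0.
\]
\end{lemma}

\begin{proof}
Put $\|K\|_{(s)}:=\sum_g|K(g)|(1+|g|/s)^4$. By (a), the moment conditions are preserved by $\mathsf S_t$. So it suffices to find $b\ge2$ such that, for all large $s$ and all $K$ satisfying these conditions,
\begin{equation}\label{eq:step}
\|\mathsf S_{b^2s^2}K\|_{(bs)}\le b^{\delta-\gamma}\|K\|_{(s)}.
\end{equation}
The lemma then follows by iteration.

Fix $b$ and take any sequence $s\to\infty$. Take functions $\chi$ with $|\chi(g)|\le(1+|g|/bs)^4$, and set $V:=\mathsf S_{b^2s^2}\chi$. Constants in this proof do not depend on $b$. We have $|V|\lesssim(1+|g|/bs)^4$.

By (b) and Cauchy--Schwarz, the functions $\mathsf S_{b^2s^2/2}\chi$ are locally equicontinuous on the scale $bs$. By (d), along a subsequence, $V$ converges locally uniformly on that scale to a function $V_\infty$ on $\R^n$. This limit is the Gaussian smoothing of a function of quartic growth. So its derivatives of order at most three are $O(1)$ on the unit ball.

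The function $V_\infty$ is invariant under permutations and under common translations of the coordinates. Its linear Taylor term at $0$ therefore vanishes. Its quadratic term is a multiple of $\sum_{i<j}(y_i-y_j)^2$. Hence there are $\beta_0,\beta_1=O(1)$ such that, for large $s$ in the subsequence,
\[
\big|V(g)-\beta_0-\mathbf 1_{\gamma=3}\,\beta_1(bs)^{-2}Q(g)\big|\lesssim b^{-\gamma}(1+|g|/s)^4.
\]
For $|g|\le bs$ this is Taylor's formula. For $|g|>bs$ it follows from the growth bound. The moment conditions give $|\sum_gKV|\lesssim b^{-\gamma}\|K\|_{(s)}$. Since the sequence was arbitrary, duality proves \eqref{eq:step} for large $b$.
\end{proof}

\subsection{Poisson equations and flows}
In the next two lemmas, $G$ is an extensive polynomial of range $O(\ell)$ whose masses all vanish. In particular, it has no terms of degree $0$ or $1$. We work in one degree at a time.

\begin{lemma}\label{lem:flow}
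There is a polynomial $w$ of range $O(\ell)$ with $G+\frac12\Gamma\nabla_0w=0$ and
\[
\|w\|_0\lesssim\ell\|G\|_0,\qquad(\E^0w^2)^{1/2}\lesssim\ell^{1/2}\|G\|_0.
\]
\end{lemma}

\begin{proof}
Write $G=\sum_gG(g)(\delta_g-\delta_o)$. Join $g$ to $o$ by a path of $O(\ell)$ distinct shapes, closing one gap at a time. A step $g_1\to g_2$ gives $\delta_{g_2}-\delta_{g_1}=\Gamma\nabla_0\eta_A$, where $A$ is the translate of $g_1$ for which the swapped bond is $\{0,1\}$. The monomials along one path are orthonormal for $\E^0$. Summing over $g$ proves both bounds.
\end{proof}

\begin{lemma}\label{lem:solve}
Let $\gamma\in\{1,2,3\}$. If $\gamma=3$, assume that $G$ has bounded range. There is an extensive polynomial $H$ of range $O(\ell)$ such that
\[
\|\nabla_0H\|_{\gamma-1}+\ell^{\gamma-3}\|H\|_1+\ell^\gamma\|G+\Sg H\|_0\preceq\|G\|_\gamma.
\]
\end{lemma}

\begin{proof}
If $\gamma\le2$, set $\beta:=0$ and split $G$ into the pieces $K=G(g)(\delta_g-\delta_o)$. If $\gamma=3$, set $\beta:=\sum_gGQ$ and use the single piece $K=G-\beta\Sg\delta_o$. By (a), this piece satisfies both moment conditions of Lemma \ref{lem:decay}.

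In either case, a piece is supported in $\{|g|\le s_K\}$, where $s_K\lesssim\ell$, and $\sum_Ks_K^\gamma\|K\|_0\lesssim\|G\|_\gamma$. Put $\tau:=\ell^2/\log^4\ell$. For $u\le\tau$, Lemma \ref{lem:decay} gives
\begin{equation}\label{eq:piece}
\|\mathsf S_uK\|_0\preceq\min(1,s_K/\sqrt u)^\gamma\|K\|_0.
\end{equation}
Define
\[
H:=-\beta\delta_o+\sum_K\int_0^\tau\mathsf S_tK\dd t.
\]
Then $G+\Sg H=\sum_K\mathsf S_\tau K$, which has the claimed bound.

For $t\le\tau$, the part of $\mathsf S_tK$ outside $\{|g|\le s_K+\sqrt{1+t}\log^2\ell\}$ is smaller than any power of $\ell^{-1}$ times $\|K\|_0$, in each of our norms. We may therefore truncate $H$ at range $O(\ell)$.

The norm $\|\nabla_0H\|_{\gamma-1}$ is controlled by the discrete gradient of the kernel, weighted by $|g|^{\gamma-1}$. Apply (c) to $\mathsf S_uK$. It shows that the times $t\in[2u,4u]$, with $u\ge1$, contribute to this norm at most
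\[
\preceq\sqrt u\,(s_K+\sqrt u)^{\gamma-1}\|\mathsf S_uK\|_0\preceq s_K^\gamma\|K\|_0.
\]
Their contribution to $\|H\|_1$ is
\[
\preceq u\,(s_K+\sqrt u)\|\mathsf S_uK\|_0\preceq\ell^{3-\gamma}s_K^\gamma\|K\|_0.
\]
Both bounds use \eqref{eq:piece}, and they are immediate for $t\le2$. Summing over dyadic $u$ and over the pieces completes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{prop:companion}}
Consider rates $\frac12(1+b[\tau_x\eta])$ and a Hamiltonian $H$. Put $u:=\nabla_0H$, and let $b^{01}$ be $b$ with $\eta_0,\eta_1$ exchanged. The function $\mathscr R$ of the proposition equals
\begin{equation}\label{eq:R}
\mathscr R=\tfrac12\Gamma\big[(1+b^{01})e^u-(1+b)\big]=\Sg H+\tfrac12\Gamma\nabla_0b+\tfrac12\Gamma\big[(e^u-1-u)+b^{01}(e^u-1)\big].
\end{equation}
We keep $\ell$ and $\mathfrak a$ fixed and treat $\e$ as a formal parameter. We take
\[
H=\sum_{k\le3}\e^kH_k,\qquad b=\sum_{k\le100}\e^kb_k,\qquad b_k=w_k+\mathbf 1_{k=1}\mathfrak a\pm\mathbf 1_{k=4}\tfrac\ell2(\eta_1-\eta_0).
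\]
Set $H_k=0$ for $k\ge4$, and $u_k:=\nabla_0H_k$. Since $\Gamma\nabla_0(\eta_1-\eta_0)=0$, the coefficient of $\e^k$ in \eqref{eq:R} has the form
\[
G_k+\Sg H_k+\tfrac12\Gamma\nabla_0w_k.
\]
Here $G_1=\frac12\Gamma\nabla_0\mathfrak a$. For $k\ge2$, the term $G_k$ is $\Gamma$ applied to a linear combination of products of the $u_j$ and at most one $b_j^{01}$, with all $j<k$.

Suppose the coefficients of order less than $k$ vanish. We claim that all masses of $G_k$ vanish. Indeed, on a large ring we have $\E^\sigma[e^H\mathscr R]=0$ for every $\sigma$, because the dynamics conserves the total spin. The coefficient of $\e^k$ in this identity is $\E^\sigma G_k=0$.

For $k\le3$, let $H_k$ be given by Lemma \ref{lem:solve} with $\gamma=4-k$. For every $k$, let $w_k$ be given by Lemma \ref{lem:flow} applied to $G_k+\Sg H_k$. Then the coefficient of order $k$ vanishes. We check by induction that
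\begin{equation}\label{eq:ind}
\|G_k+\Sg H_k\|_0\preceq\ell^{k-4},\qquad\|b_k\|_0\preceq\max(1,\ell^{k-3}),
\end{equation}
and that, for $k\le3$,
\[
\|u_k\|_{3-k}+\|b_k\|_{3-k}\preceq1,\qquad\|H_k\|_1\preceq\ell^{k-1}.
\]
For $k\le3$, submultiplicativity and the earlier bounds give $\|G_k\|_{4-k}\preceq1$. The two lemmas then give all the bounds at order $k$, including $\|w_k\|_{3-k}\preceq1$. For $k\ge4$, each product in $G_k$ contains at most one $b_j$, with $j\le k-1$. So $\|G_k\|_0\preceq\ell^{k-4}$, and Lemma \ref{lem:flow} closes the induction.

Now give $\e$ its true value. The Hamiltonian does not depend on the sign $\pm$, which first enters at order four. Since $\e\ell\le\e^{1/10}$, we have $\|H\|_1\preceq\e$. Put $\tilde w^\pm:=\sum_k\e^kw_k$. By \eqref{eq:ind} and Lemma \ref{lem:flow},
\[
\|\tilde w^\pm\|_0\preceq\sum_k(\e\ell)^k\ell^{-3}\lesssim\e^{14/5},\qquad(\E^0|\tilde w^\pm|^2)^{1/2}\preceq\sum_k(\e\ell)^k\ell^{-7/2}\lesssim\e^{13/4}.
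\]
Finally, only terms of order at least $101$ remain in \eqref{eq:R}. Therefore $|\mathscr R^\pm|\preceq N\e^{101}\ell^{97}\lesssim\e^{87/10}$. \qed

\section{Proof of Theorem \ref{thm:comp}}\label{sec:comp}

Set $k:=(R+3)^2$ and $m:=\lfloor c_0\e^{-1/(k+1)}\rfloor$, where $c_0$ is small. The main step is the following claim. Let $F$ be increasing with values in $[0,1]$, let $s\in[1,2]$, and let $h^+$ be obtained from $h^-$ by raising one local minimum $z$. Then
\begin{equation}\label{eq:one}
\PP_sF(h^+)-\PP_sF(h^-)\ge-Ce^{-cm}.
\end{equation}

\subsection{Reduction to \eqref{eq:one}}
The function $\PP_sF$ is exactly non-decreasing under vertical shifts by $2$. If $h'\le h$, shift $h'$ upward as far as possible while keeping it below $h$. Then $h$ is reached by raising at most $N^2$ local minima. By \eqref{eq:one}, $\PP_sF$ is within $CN^2e^{-cm}$ of the increasing function $h\mapsto\sup_{h'\le h}\PP_sF(h')$. Split $[0,t]$ into steps with lengths in $[1,2]$ and iterate. This proves the theorem.

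\subsection{Localization}
Give each bond a rate-one Poisson clock with uniform marks, which decide whether a swap occurs. On each side of $z$, divide the nearest $m$ bonds into stretches of $R+1$ bonds. Call a stretch silent if none of its clocks rings before time $s$. With probability $1-Ce^{-cm}$, there is a silent stretch on each side.

Choose the \emph{farthest} silent stretch on each side, and let $I$ be the set of bonds between them. Condition on $I$ and on all clocks and marks outside $I$. The clocks in $I$ are still independent Poisson processes. The inside and outside evolve independently, and the outside evolution is the same for $h^+$ and $h^-$. It is thus enough to prove \eqref{eq:one} for the generator $\LL_I$ that uses only the bonds of $I$. Note that $|I|\le2m+1$.

\subsection{The evolution of gradients}
Encode a pair $h^-<h^+$ that differs at one site by the word $\mathsf w$ of spins in the window. The two differing spins are replaced by a single letter $\ast$, which stands for $+-$ in $h^+$ and for $-+$ in $h^-$. Put $\omega_F(\mathsf w):=F(h^+)-F(h^-)\in[0,1]$. We claim that
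\[
\omega_{\LL_IF}=(\mathsf K_0+\e\mathsf K_1)\,\omega_F
\]
for matrices $\mathsf K_0,\mathsf K_1$ that we now describe.

Consider first the symmetric part. A swap that does not touch $\ast$ transposes two letters. The swap inside $\ast$ contributes $-\omega_F(\mathsf w)$. For a neighboring letter $a=\pm$, telescoping gives
\[
F(+\,a\,-)-F(-\,a\,+)=\omega_F(\ast a)+\omega_F(a\ast).
\]
So the swap between $\ast$ and $a$ contributes $\frac12\omega_F$ at the word with these letters transposed. Thus $\mathsf K_0$ performs each adjacent transposition of letters at rate $\frac12$. It also has killing at rate $\frac12$ for each end of the word that $\ast$ occupies.

Consider next the perturbation. A bond at distance more than $R+1$ from $\ast$ has the same rate in $h^+$ and $h^-$. It contributes a bounded multiple of the increment of $\omega_F$ under one transposition. For a nearer bond $x$, each $\nabla_xF(h^\pm)$ is either zero or $\pm\omega_F(\mathsf w')$, where $\mathsf w'$ is a rearrangement of at most $R+3$ consecutive letters of $\mathsf w$. So $\mathsf K_1$ has entries $O(m)$, and it only connects words that are at most $k$ transpositions apart.

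The matrix $\mathsf B:=\mathsf K_0+2m$ is non-negative, with diagonal entries at least $1$ and row sums at most $2m$. Hence $|\e\mathsf K_1|\le\e'\mathsf B^k$ entrywise, where $\e'=Cm\e$. Expanding the exponentials gives, entrywise,
\[
\big|e^{s(\mathsf B+\e\mathsf K_1)}-e^{s\mathsf B}\big|\le e^{s\mathsf B}\big(e^{s\e'\mathsf B^k}-1\big)=\sum_{n\ge0}a_n\frac{s^n\mathsf B^n}{n!}.
\]
Since $s\in[1,2]$, the coefficients satisfy
\[
0\le a_n=\sum_{1\le j\le n/k}\frac{(s\e')^j}{j!}\,\frac{n!}{(n-jk)!\,s^{jk}}\le e^{2\e'n^k}-1.
\]
If $c_0$ is small, then $a_n\le1$ for all $n\le10m$. These terms are dominated by the corresponding terms of $e^{s\mathsf B}$. After multiplication by $e^{-2ms}$, the terms with $n>10m$ have row sums at most
\[
e^{-2ms}\,2^{-10m}\exp\big(4ms+s\e'(4m)^k\big)\le e^{-m}.
\]
Therefore $e^{s(\mathsf K_0+\e\mathsf K_1)}\omega_F\ge-e^{-m}$, which proves \eqref{eq:one}. \qed

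\appendix
\section{General estimates}

We prove Lemma \ref{lem:gibbs}.

\subsection{Weak dependence}
The single-site conditional probabilities show that $|\lambda|\lesssim\|H\|_0$. The Dobrushin coefficient between $x$ and $y$ is at most a constant times the total weight of the monomials of $H$ that contain both sites. The row and column sums of these coefficients are thus $\preceq\e$.

Let $\mu_V$ be the conditional law on an arc $V$, given arbitrary spins outside it. We allow $V=\T_N$. By \cite{Ku}, every function $F$ satisfies
\begin{equation}\label{eq:conc}
\mu_V\big(|F-\mu_V(F)|\ge u\big)\le2\exp\Big(-cu^2\big/\textstyle\sum_x(\operatorname{osc}_xF)^2\Big),
\end{equation}
where $\operatorname{osc}_x$ is the oscillation in the spin at $x$.

Write $S_I:=\sum_{x\in I}\eta_x$. The monomials of $H$ that cross the boundary of $V$ have total weight $O(\|H\|_1)$. So Dobrushin's comparison theorem \cite[Theorem 8.20]{Ge} and $\mu(\eta_0)=0$ give
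\begin{equation}\label{eq:mean}
|\mu_V(S_I)|\lesssim1\qquad\text{for all }I\subseteq V.
\end{equation}

\subsection{The good set}
By \eqref{eq:conc}, \eqref{eq:mean} and a union bound, the condition on arcs fails with probability at most $e^{-c\Lambda^4}$.

On an arc of length $O(\ell)$, the marginal of $\mu$ is at most twice the uniform measure, because $\ell\|H\|_0\to0$. Under the uniform measure, a polynomial of degree $n$ exceeds $u$ times its $L^2$ norm with probability at most $C\exp(-cu^{2/n})$ \cite[Theorem 9.23]{OD}. Apply this to $\tilde w^\pm$ with $u=\e^{-1/25}$. The degree depends only on $R$. So, for small $\kappa=\kappa(R)$, the second condition in $\G$ also fails with probability at most $e^{-\Lambda^4}$.

\subsection{Prescribing a profile}
Let $V$ be an arc of length $n\ge\e^{-1}$, and put $q_s:=\mu_V(S_V=s)$. We first show that
\begin{equation}\label{eq:llt}
q_s\ge e^{-C\Theta^2}\qquad\text{whenever }s\equiv n\!\!\pmod 2\ \text{ and }\ |s|\le3\Theta\sqrt n.
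\end{equation}
Let $\eta^{(x)}$ be $\eta$ with the spin at $x$ flipped. Define
\[
U^\pm:=\sum_{x\in V}\mathbf 1_{\eta_x=\pm1}\big(\mu(\eta^{(x)})/\mu(\eta)\big)^{1/2}.
\]
Flipping one spin shows that $\mu_V(U^-;S_V=s)=\mu_V(U^+;S_V=s+2)$. Summing over $s$, we see that $U^+$ and $U^-$ have the same mean, which is at least $n/4$. Both have single-spin oscillations $O(1)$. By \eqref{eq:conc}, for any fixed $C_1\ge1$,
\[
|q_{s+2}-q_s|\le CC_1\Theta n^{-1/2}(q_s+q_{s+2})+Ce^{-cC_1^2\Theta^2}.
\]
By \eqref{eq:conc} and \eqref{eq:mean}, some $s_0=O(\sqrt n)$ has $q_{s_0}\gtrsim n^{-1/2}$. Iterating from $s_0$ over $O(\Theta\sqrt n)$ steps loses a factor $e^{CC_1\Theta^2}$. The additive errors are negligible if $C_1$ is large. This proves \eqref{eq:llt}.

Using \eqref{eq:conc} once more, we may also require that all partial sums in $V$ be at most $C_2\Theta\sqrt n$, for a large constant $C_2$. This changes only the constant in \eqref{eq:llt}.

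Now partition $\T_N$ into $O(\Theta^6\log\frac1\e)$ arcs, with one endpoint at the origin. Choose them so that an arc at distance $\e^{-2}d$ from the origin has length $n\asymp\Theta^{-6}\e^{-2}(1+d)$. At each endpoint $x$, prescribe the admissible height nearest to $\e^{-1}f(\e^2x)$. The prescribed increments are at most $3\Theta\sqrt n$, and they sum to zero.

Our lower bound for one arc holds for all outside spins. So all arcs have the prescribed increment and the stated partial sums with probability at least
\[
\exp\big(-C\Theta^8\log\tfrac1\e\big)\ge e^{-\Lambda^2}.
\]
On this event, $|\e h_x-f(\e^2x)|\lesssim\Theta\e\sqrt n\lesssim\Theta^{-2}(1+d)^{1/2}$ on each arc. This proves Lemma \ref{lem:gibbs}. \qed

\begin{thebibliography}{MQR}
\bibitem[ACH]{ACH} A. Aggarwal, I. Corwin, M. Hegde, KPZ fixed point convergence of the ASEP and stochastic six-vertex models, arXiv:2412.18117.
\bibitem[AL]{AL} M. Avellaneda, F.-H. Lin, Compactness methods in the theory of homogenization, \emph{Comm. Pure Appl. Math.} 40 (1987).
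\bibitem[BG]{BG} L. Bertini, G. Giacomin, Stochastic Burgers and KPZ equations from particle systems, \emph{Comm. Math. Phys.} 183 (1997).
\bibitem[DOV]{DOV} D. Dauvergne, J. Ortmann, B. Vir\'ag, The directed landscape, \emph{Acta Math.} 229 (2022).
\bibitem[DT]{DT} A. Dembo, L.-C. Tsai, Weakly asymmetric non-simple exclusion process and the Kardar--Parisi--Zhang equation, \emph{Comm. Math. Phys.} 341 (2016).
\bibitem[FQ]{FQ} T. Funaki, J. Quastel, KPZ equation, its renormalization and invariant measures, \emph{Stoch. PDE Anal. Comput.} 3 (2015).
\bibitem[FUY]{FUY} T. Funaki, K. Uchiyama, H.-T. Yau, Hydrodynamic limit for lattice gas reversible under Bernoulli measures, in \emph{Nonlinear Stochastic PDEs}, Springer, 1996.
\bibitem[Ge]{Ge} H.-O. Georgii, \emph{Gibbs Measures and Phase Transitions}, 2nd ed., de Gruyter, 2011.
\bibitem[GJ]{GJ} P. Gon\c calves, M. Jara, Nonlinear fluctuations of weakly asymmetric interacting particle systems, \emph{Arch. Ration. Mech. Anal.} 212 (2014).
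\bibitem[GJS]{GJS} P. Gon\c calves, M. Jara, S. Sethuraman, A stochastic Burgers equation from a class of microscopic interactions, \emph{Ann. Probab.} 43 (2015).
\bibitem[GRS]{GRS} P. Gon\c calves, M. C. Ricciuti, G. Sch\"utz, Stochastic Burgers equation from non-product stationary measures via a generalised second-order Boltzmann--Gibbs principle, arXiv:2510.13549.
\bibitem[GP]{GP} M. Gubinelli, N. Perkowski, Energy solutions of KPZ are unique, \emph{J. Amer. Math. Soc.} 31 (2018).
\bibitem[HQ]{HQ} M. Hairer, J. Quastel, A class of growth models rescaling to KPZ, \emph{Forum Math. Pi} 6 (2018).
\bibitem[JM]{JM} M. Jara, O. Menezes, Non-equilibrium fluctuations of interacting particle systems, arXiv:1810.09526.
\bibitem[KPZ]{KPZ} M. Kardar, G. Parisi, Y.-C. Zhang, Dynamic scaling of growing interfaces, \emph{Phys. Rev. Lett.} 56 (1986).
\bibitem[KL]{KL} C. Kipnis, C. Landim, \emph{Scaling Limits of Interacting Particle Systems}, Springer, 1999.
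\bibitem[KSZ]{KSZ} B. Ko{\l}odziejek, E. Sorensen, X. Zeng, KPZ and Edwards--Wilkinson scale fluctuation bounds for a generalized class of lattice growth models, arXiv:2612.24334.
\bibitem[Ku]{Ku} C. K\"ulske, Concentration inequalities for functions of Gibbs fields with application to diffraction and random Gibbs measures, \emph{Comm. Math. Phys.} 239 (2003).
\bibitem[MQR]{MQR} K. Matetski, J. Quastel, D. Remenik, The KPZ fixed point, \emph{Acta Math.} 227 (2021).
\bibitem[OD]{OD} R. O'Donnell, \emph{Analysis of Boolean Functions}, Cambridge University Press, 2014.
\bibitem[QS]{QS} J. Quastel, S. Sarkar, Convergence of exclusion processes and the KPZ equation to the KPZ fixed point, \emph{J. Amer. Math. Soc.} 36 (2023).
\bibitem[V]{V} B. Vir\'ag, The heat and the landscape I, arXiv:2008.07241.
\bibitem[Wu]{Wu} X. Wu, The KPZ equation and the directed landscape, arXiv:2301.00547.
\bibitem[Y18]{Y18} K. Yang, Stochastic Burgers equation via energy solutions from non-stationary particle systems, arXiv:1810.02836.
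\bibitem[Y23]{Y23} K. Yang, Fluctuations for some non-stationary interacting particle systems via Boltzmann--Gibbs principle, arXiv:2204.08456.
\bibitem[Y24]{Y24} K. Yang, KPZ equation from ASEP plus general speed-change drift, arXiv:2409.10513.
\end{thebibliography}

\end{document}
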